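\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SW}{\mathrm{SW}}

\begin{document}

\title[Exotic contactomorphisms via bypass triangles]{Infinitely generated groups of exotic contactomorphisms via bypass triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented irreducible 3-manifold with $b_1\geq2$ has a contact structure whose formally trivial contact mapping classes form an infinitely generated group. For each $j\geq1$ it also has a contact structure whose contactomorphism group has infinitely generated $\pi_j$. The examples are obtained by attaching bypass triangles to fillable contact structures. The same method shows that spaces of overtwisted contact structures detect the Thurston norm.
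\end{abstract}

\maketitle

\tableofcontents

Let $M$ be a closed, connected, oriented 3-manifold. Write $\CC(M)$ for the space of positive cooriented contact structures on $M$, and $\PP(M)$ for the space of cooriented plane fields. By Gray's theorem, the orbit map $\Diff_+(M)\to\CC(M)$ of a contact structure $\zeta$ is a fibration. Its fiber is the group $\Cont(M,\zeta)$ of coorientation-preserving contactomorphisms, so there are boundary maps $\partial:\pi_k(\CC(M),\zeta)\to\pi_{k-1}\Cont(M,\zeta)$. The part of this topology which plane fields do not see is
$$E_k(M,\zeta)=\ker\big(\pi_k(\CC(M),\zeta)\to\pi_k(\PP(M),\zeta)\big),\qquad k\geq1.$$
Elements of $\partial E_k(M,\zeta)$ are called {\em formally trivial}, and the nontrivial ones among them {\em exotic}. Nothing exotic survives if an overtwisted disk is held fixed; see \cite[Theorem 3.1.1]{El1} and \cite[Theorem 1.2]{BEM}.

\begin{thm}[Eliashberg]\label{Eli}
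Let $A\subset M$ be a closed set with connected complement and $\Delta\subset M\setminus A$ a disk. Fix a contact germ along $A\cup\Delta$ for which $\Delta$ is a standard overtwisted disk. Then the contact structures with this germ include into the plane fields with this germ by a weak homotopy equivalence.
\end{thm}

Much less is known when the disk may move. Vogel~\cite{Vo}, proving statements attributed to Chekanov, showed that one overtwisted structure on $S^3$ contains non-isotopic overtwisted disks. Fern\'andez~\cite{Fe} found a class of overtwisted structures which satisfy the $h$-principle with no disk fixed. Computations in the tight case can be found in~\cite{GM,FMP}. Fern\'andez and Mu\~noz-Ech\'aniz~\cite{FM} constructed free abelian groups of exotic mapping classes on connected sums, of finite rank growing with the number of summands.

This leaves a basic finiteness question. In dimension four, exotic diffeomorphisms~\cite{Ru} and exotic symplectomorphisms~\cite{SS} can form infinitely generated groups. Can the same happen for contact 3-manifolds? If $M$ is Haken, the homotopy groups of $\Diff_0(M)$ are finitely generated~\cite{Ha1,Ha2}, as are those of each component of $\PP(M)$, so any infinite generation would have to come from contact geometry. To our knowledge no example was known. We show that there are many.

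\begin{thm}\label{main}
Let $M$ be a closed, oriented, irreducible 3-manifold with $b_1(M)\geq2$. There are overtwisted contact structures $\zeta_1,\zeta_2,\dots$ on $M$ such that:
\begin{enumerate}
\item the formally trivial subgroup of $\pi_0\Cont(M,\zeta_1)$ is not finitely generated;
\item for $k\geq2$, neither $\pi_{k-1}\Cont(M,\zeta_k)$ nor $\pi_k(\CC(M),\zeta_k)$ is finitely generated.
\end{enumerate}
\end{thm}

This applies to $T^3$, and to hyperbolic manifolds, for which $\Diff_0(M)$ is contractible. We can also locate the Euler classes where exotic phenomena occur.

\begin{thm}\label{norm}
Let $M$ be closed, oriented and irreducible with $b_1(M)\geq1$, and fix $k\geq1$. The unit ball of the dual Thurston norm is the convex hull of the Euler classes of the overtwisted contact structures $\zeta$ with $E_k(M,\zeta)\neq0$.
\end{thm}

Our starting point is Huang's proof~\cite{Hu1} of the classification of overtwisted structures. He observed that attaching a {\em bypass triangle} $\triangle$ amounts to replacing a Darboux ball by one particular overtwisted ball. The operation can therefore be performed anywhere and commutes with other modifications. It also erases the difference between homotopic contact structures, which he calls {\em stable isotopy}. We show that information erased from $\pi_0$ by $k$ bypass triangles reappears in $\pi_k$.

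\begin{thm}\label{general}
Let $(Z,\omega)$ be a weak symplectic filling of $(M,\xi)$ such that $H_1(M;\R)\to H_1(Z;\R)$ is onto. Let $\zeta=\xi\ast\triangle^k$ be obtained by attaching $k\geq1$ bypass triangles.
\begin{enumerate}
\item The group $\pi_{k-1}\Cont(M,\zeta)$ contains an exotic element. If $k=1$, there are two overtwisted disks which are not contact isotopic.
\item Suppose that $[\omega|_M]$ is not a real multiple of $e(\xi)$. If $k\geq2$, then $\partial E_k(M,\zeta)$ is not finitely generated. If $k=1$, then $E_1(M,\zeta)$ is not finitely generated, and there are infinitely many contact isotopy classes of overtwisted disks.
\end{enumerate}
\end{thm}

Several other ideas are borrowed. Comparing overtwisted disks through chains of disjoint ones goes back to Dymara~\cite{Dy} and Vogel~\cite{Vo}. Bennequin inequalities were related to adjunction inequalities by handle attachment in~\cite{AM,LM,MR}. The invariant in Section~6 is due to Konno~\cite{Ko}. The route from taut foliations to Seiberg--Witten theory and the Thurston norm is that of Kronheimer and Mrowka~\cite{KM2}. Our obstruction is presumably related to the families contact invariant of~\cite{Mu}, which we do not use. We do not decide whether the whole group $\pi_0\Cont(M,\zeta)$ can be infinitely generated, nor whether there are tight examples.

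Section~1 collects the results we quote, and Section~2 describes the strategy. Section~3 introduces a complex of disks. In Section~4 we associate a cycle in this complex to $k$ bypass triangles, and in Section~5 we realize it by contactomorphisms. Sections~6 and~7 show that its translates are linearly independent. The theorems are proved in Section~8.

\section{Preliminaries}

Homology of simplicial complexes is reduced, with coefficients in $\F$. A compact family that is fixed near a set is understood to be fixed on a common neighborhood. Paths of plane fields are taken to be smooth, and Gray isotopies are stationary wherever the contact structure does not vary.

\begin{defn}
A {\em violating disk} is an embedded oriented disk whose boundary is a positively transverse knot with self-linking number $sl\geq1$.
\end{defn}

This condition is $C^1$-open, so a violating disk has disjoint violating parallel copies arbitrarily close to it. By the Bennequin inequality for tight structures~\cite{El2}, every neighborhood of a violating disk contains a standard overtwisted disk. Conversely, every neighborhood of an overtwisted disk contains a violating disk, bounded by a transverse push-off of its boundary.

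We will use Theorem~\ref{Eli} in the following form.

\begin{lemma}\label{moving}
Let $(B,B')$ be a finite CW pair, with $B$ covered by finitely many subcomplexes $B_v$. For each $v$ let $A_v\subset M$ be a finite disjoint union of disks carrying a contact germ, one of the disks being standard overtwisted. Assume $A_v\cap A_w=\emptyset$ whenever $v\neq w$ and $B_v\cap B_w\neq\emptyset$. Let $(\eta_b)_{b\in B}$ be plane fields which are contact for $b\in B'$ and have the given germ along $A_v$ for $b\in B_v$. Then $\eta$ is homotopic relative to $B'$, through such families, to a family of contact structures. The same holds relative to a ball disjoint from all $A_v$, near which $\eta$ is a fixed contact structure.
\end{lemma}

\begin{proof}
To a cell $c$ associate the spaces of plane fields and of contact structures with the prescribed germs along the ball and along those $A_v$ with $c\subset B_v$. These two spaces are weakly equivalent by Theorem~\ref{Eli}, and they can only shrink when we pass to a cell in the boundary of $c$. We may therefore compress the cells one at a time, in order of dimension and relative to their boundaries. Each homotopy extends over the higher cells within their own spaces of plane fields.
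\end{proof}

A {\em cap} of a contact manifold is a compact symplectic manifold which has it as strongly concave boundary. Legendrian surgery preserves weak fillability~\cite{EH}, and every weakly fillable contact 3-manifold has a simply connected cap~\cite{EMM}. The next lemma is standard; compare~\cite{El3}.

\begin{lemma}\label{glue}
Let $(M,\xi)$ be a weakly convex boundary component of $(Z,\omega)$, and let $(V,\omega_V)$ be a simply connected cap of $(M,\xi)$. Then $\omega$ extends to a symplectic form on $Z\cup_MV$. Its anticanonical bundle is obtained by gluing those of $Z$ and $V$ by the identity of $\xi$.
\end{lemma}

\begin{proof}
Write $\omega_V=d(t\lambda)$ near $\partial V=\{t=1\}$, where $\xi=\ker\lambda$. Since $H^3(V,M)=H_1(V)=0$, there is a closed form $\Omega$ on $V$ which near $\partial V$ is the pullback of $\omega|_M+d\gamma$, for some 1-form $\gamma$ on $M$. Attach to $Z$ a collar $[0,C]\times M$ with the form $\omega|_M+d(\rho(t)\gamma)+d(t\lambda)$. Here $\rho$ vanishes until $t$ is large and then increases slowly to $1$. The square of this form is
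$$2\,dt\wedge(\lambda+\rho'\gamma)\wedge(\omega|_M+\rho\,d\gamma+t\,d\lambda)>0.$$
For large $C$ it extends over $V$ as the symplectic form $C\omega_V+\Omega$. Throughout the collar, $\xi$ is a symplectic subbundle with trivial complement.
\end{proof}

For a spin$^c$ structure $\s$ on a closed oriented 4-manifold $X$, let $d(\s)$ be the expected dimension of the Seiberg--Witten moduli space. All invariants are taken modulo~2. Blowing up, with $c_1$ evaluating to $1$ on the exceptional sphere, changes neither $d(\s)$ nor $\SW(X,\s)$~\cite{FS}.

\begin{thm}[Taubes \cite{Ta1,Ta2}]\label{Taubes}
Let $(X,\omega)$ be closed and symplectic with $b^+\geq2$ and canonical spin$^c$ structure $\s_\omega$. Then $\SW(X,\s_\omega)=1$, and $\SW(X,\s)=0$ whenever $(c_1(\s)-c_1(\s_\omega))\cdot[\omega]<0$.
\end{thm}

Suppose $d(\s)=-k$ and $b^+(X)\geq k+2$. A bundle with fiber $(X,\s)$ over a closed $k$-manifold has a {\em families invariant}, the number of solutions for a generic family of metrics and perturbations~\cite{LL}. We need one case of the gluing formula in~\cite{BK}.

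\begin{thm}[Baraglia--Konno]\label{BK}
Let $b_1(X)=0$, $b^+(X)\geq k+2$ and $d(\s)=0$. Let $N$ be closed and simply connected with $b^+(N)=k$, and let $\s_N$ satisfy $c_1(\s_N)^2=\mathrm{sign}(N)$. Let $f_1,\dots,f_k$ be commuting diffeomorphisms of $N$ which preserve $\s_N$ and are the identity on a common ball. Then the families invariant of their mapping torus over $T^k$, with fiber $(X\#N,\s\#\s_N)$, is
$$\SW(X,\s)\cdot\langle w_k(H^+(N)),[T^k]\rangle.$$
\end{thm}

\section{Outline of the proof}

\noindent\textit{Step 1.} Disjoint violating disks span a simplicial complex $\KK$ on which contactomorphisms act. A bypass triangle contains two distinguished violating disks, and they intersect. So $k$ triangles give a join of $k$ pairs of points, which is a $(k-1)$-sphere $z$ in $\KK$. We show that $z$ is swept out by a formally trivial sphere of contactomorphisms.

\medskip
\noindent\textit{Step 2.} A linear relation among translates of $z$ involves finitely many disks. Attaching a Weinstein handle near the boundary of each one turns them into closed surfaces violating the adjunction inequality, all in a single closed 4-manifold $X$. Two further handles undo a bypass triangle, and contribute a summand $S^2\times S^2$. Thus each translate of $z$ exhibits $X$ as a symplectic manifold stabilized $k$ times. Theorems~\ref{Taubes} and~\ref{BK} then rule out the relation.

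\medskip
\noindent\textit{Step 3.} For $k\geq2$ this gives a homomorphism onto an infinite vector space. For $k=1$ it gives only a crossed homomorphism. We attach one more bypass triangle, after which the group acts trivially and the map becomes a homomorphism.

\section{The complex of violating disks}

Let $\KK=\KK(M,\zeta)$ be the simplicial complex whose vertices are the violating disks themselves, not their isotopy classes. Its simplices are the finite sets of pairwise disjoint disks.

\begin{lemma}\label{trivial}
Contact isotopic contactomorphisms induce the same map on $H_*(\KK)$.
\end{lemma}

\begin{proof}
Let $K\subset\KK$ be a finite subcomplex, and choose a very close disjoint parallel copy $D'$ of each vertex $D$. If $g$ is close enough to the identity, both $D\mapsto D$ and $D\mapsto gD$ are contiguous on $K$ to $D\mapsto D'$. Hence the image of any homology class is locally constant along a contact isotopy.
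\end{proof}

Fix a violating disk $D_*$. Let $B$ be a finite polyhedron and $h:B\to\Cont(M,\zeta)$ a continuous map. We call $f:B\to|\KK|$ {\em adapted to $h$} if each vertex $D$ is disjoint from $h_b(D_*)$ for all $b$ in the closed support of the $D$-coordinate of $f$.

\begin{lemma}\label{adapted}
Adapted maps exist and are unique up to homotopy.
\end{lemma}

\begin{proof}
Take close parallel copies $D_0,\dots,D_{\dim B}$ of $D_*$, disjoint from $D_*$ and from each other. Pass to the barycentric subdivision of a fine triangulation of $B$, and send the barycenter $v$ of a $j$-simplex to $h_v(D_j)$. This is an adapted simplicial map. Given $\delta>0$, we can arrange that all disks used at $b$ lie in the $\delta$-neighborhood of $h_b(D_*)$.

Given two adapted maps, compactness provides $\delta>0$ such that the disks which they use at $b$ are at distance more than $\delta$ from $h_b(D_*)$. Both maps are then linearly homotopic to the one just constructed.
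\end{proof}

Define $o:\pi_j\Cont(M,\zeta)\to H_j(\KK)$ by $o(h)=f_*[S^j]$, with $f$ adapted to $h$. Lemma~\ref{adapted} for $S^j\times[0,1]$ shows that $o$ is well defined. The same lemma for $S^j\vee S^j$ shows that $o$ is a homomorphism when $j\geq1$. For $j=0$ we have $o(g)=[gD_*]+[D_*]$. If a contactomorphism $\phi$ fixes $D_*$, then
\begin{equation}\label{equiv}
o(\phi h\phi^{-1})=\phi\cdot o(h).
\end{equation}

\section{Bypass triangle attachments}

Let $\xi_\triangle$ be the contact structure on $S^3$ supported by the open book with annular page and monodromy $\tau^{-1}$, where $\tau$ is the right-handed Dehn twist. We define $\xi\ast\triangle^k$ to be the connected sum of $\xi$ with $k$ copies of $\xi_\triangle$. We regard it as a contact structure on $M$ which differs from $\xi$ only in the interiors of disjoint Darboux balls $\beta_1,\dots,\beta_k$.

\begin{rmk}
By the computation of the Hopf invariant in~\cite{Hu2}, this agrees with the bypass triangle attachment of~\cite[Section 5]{Hu1}. Our proofs use only the definition just given.
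\end{rmk}

The binding is a negative Hopf link $T^+\cup T^-$. An orientation-preserving involution of the annulus which exchanges its boundary circles and commutes with $\tau$ induces a diffeomorphism $\sigma$ of $S^3$ exchanging $T^+$ and $T^-$. Since $\sigma$ preserves the open book, $sl(T^+)=sl(T^-)$. The whole binding has self-linking number $-\chi(\text{page})=0$, and this equals $sl(T^+)+sl(T^-)-2$. Hence $sl(T^\pm)=1$. Choose a disk $D^+$ bounded by $T^+$, and put $D^-=\sigma(D^+)$. Both are violating disks.

Let $L,L'$ be the cores of two pages, oriented parallel to $T^+$. The involution $\sigma$ preserves each of them and reverses its orientation. Their page framing is $+1$, and
$$lk(L,L')=1,\qquad lk(T^\pm,L)=lk(T^\pm,L')=\pm1.$$
We may assume that $L$ and $L'$ are Legendrian, with contact framing equal to the page framing. Legendrian surgery on both changes the monodromy to $\tau$, and so produces the standard tight sphere~\cite{Et}.

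We form the connected sums away from all these objects, and write $D_i^\pm,L_i,L_i'$ for their copies in $\beta_i$. Put $H=\bigcup_i(L_i\cup L_i')$. Legendrian surgery on $H$ turns $\xi\ast\triangle^k$ back into $\xi$, by a contactomorphism which is the identity outside the balls.

\begin{defn}
The {\em triangle cycle} $z\in H_{k-1}(\KK(M,\xi\ast\triangle^k))$ is the class of the sphere
$$O=\{D_1^+,D_1^-\}\ast\cdots\ast\{D_k^+,D_k^-\}.$$
\end{defn}

Let $N^\circ$ be the 4-ball with $0$-framed 2-handles attached along the Hopf link $L\cup L'$. It is a punctured $S^2\times S^2$. Pushing the interiors of $D^\pm$ into the ball along a collar gives proper disks $P^\pm\subset N^\circ$ with boundaries $T^\pm$.

\begin{lemma}\label{reflect}
There is a diffeomorphism $f$ of $N^\circ$, equal to the identity near $\partial N^\circ$ and acting by $-1$ on $H_2(N^\circ;\Z)$, such that $f(P^+)$ meets $P^-$ in exactly three points. These intersections are transverse and positive, and do not lie on $P^+$.
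\end{lemma}

\begin{proof}
Extend $\sigma$ over the ball, as a product on the collar, and then over the handles. The extension takes $P^+$ to $P^-$. It acts by $-1$ on $H_2$ because it reverses both attaching circles.

In $\partial N^\circ\cong S^3$ the link $T^+\cup T^-$ is the binding of the open book with monodromy $\tau$. So it consists of two oriented fibers of a Hopf fibration. There is an isotopy $\rho_t$ of $\partial N^\circ$ from $\sigma$ to the identity such that $\rho_t(T^+)$ is always a fiber and never returns to $T^-$ after leaving it. Indeed, first rotate $T^-$ to $T^+$ through fibers. The resulting diffeomorphism preserves the oriented unknot $T^+$. It is isotopic to the identity through such maps, since the mapping class group of a solid torus relative to its boundary is trivial.

Add a collar to $N^\circ$, extend $P^\pm$ as products, and let $f$ be $\sigma$ together with the trace of $\rho_t$. Then $f(P^+)$ coincides with $P^-$ along a subdisk and misses it elsewhere. Over a slightly larger subdisk it is the graph of a normal section which is nonzero on the boundary. After an isotopy of $f$, the zeros of this section are transverse, have the same sign, and avoid $P^+$.

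It remains to count them. Let $A,A'\in H_2(N^\circ;\Z)$ be the classes of the handles. Then $A^2=A'^2=0$, $A\cdot A'=1$ and $P^\pm\cdot A=P^\pm\cdot A'=\pm1$. The closed cycle $f(P^+)-P^+$ pairs to $-2$ with both $A$ and $A'$, so it equals $-2(A+A')$. Therefore
$$f(P^+)\cdot P^-=P^+\cdot P^--2(A+A')\cdot P^-=-1+4=3.\qedhere$$
\end{proof}

\section{Contactomorphisms induced by bypass triangles}

Let $\zeta=\xi\ast\triangle^k$, and fix a further Darboux ball $\beta$ disjoint from the $\beta_i$. All families, homotopies and isotopies in this section are stationary near $\beta$.

\begin{prop}\label{realize}
There are a violating disk $D_*\subset M\setminus\beta$ and an element $c\in E_k(M,\zeta)$ such that $o(\partial c)=z$.
\end{prop}

\begin{proof}
Let $V$ be a ball disjoint from $\beta$ and the $\beta_i$. A full Lutz twist inside $V$ gives a contact structure $\hat\zeta$ with a violating disk $\hat D\subset V$. It is joined to $\zeta$ by a path of plane fields $\eta_t$ supported in $V$; see \cite[Section 4.5]{Ge}.

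For each vertex $v=D_i^\pm$ of $O$, choose a standard overtwisted disk $\Delta_i^\pm\subset\beta_i$ disjoint from $D_i^\pm$, near a parallel copy of it. Put
$$A_v=D_i^\pm\cup\Delta_i^\pm,\qquad O_v=\{b\in O: b_v\geq1/(2k)\},$$
where $b_v$ is the barycentric coordinate. The polyhedra $O_v$ cover $O$, and those of opposite vertices are disjoint. Apply Lemma~\ref{moving} to the family $(b,t)\mapsto\eta_t$ on $(O\times[0,1],O\times\{0,1\})$, with the cover $O_v\times[0,1]$. We obtain paths $p_b$ of contact structures from $\zeta$ to $\hat\zeta$ which are stationary near $A_v$ for $b\in O_v$. Gray's theorem gives contactomorphisms $g_b:(M,\zeta)\to(M,\hat\zeta)$ which are the identity near $A_v$ for $b\in O_v$.

Take $b_0=D_1^+$ as the base point of $O$. The loops $p_{b_0}p_b^{-1}$ define an element $c\in\pi_k(\CC(M),\zeta)$. It lies in $E_k$ because, as a family of paths of plane fields, $p_b$ is homotopic to a constant family. Its boundary is represented by $h_b=g_b^{-1}g_{b_0}$.

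Set $D_*=g_{b_0}^{-1}(\hat D)$. Then $h_b(D_*)=g_b^{-1}(\hat D)$ is disjoint from the disk $v$ for $b\in O_v$. So the map $O\to O\subset|\KK|$ with coordinates proportional to $\max(b_v-1/(2k),0)$ is adapted to $h$. It is linearly homotopic to the inclusion of $O$.
\end{proof}

Next we produce translates of $z$. Let $\phi$ be a contactomorphism together with a smooth isotopy $\phi_t$ from the identity to $\phi$. The loop $(\phi_t)_*\zeta$ is an oriented plane bundle over $S^1\times M$. Write its Euler class as
$$e(\zeta)+[dt]\cup\alpha(\phi),\qquad\alpha(\phi)\in H^1(M;\Z).$$
Up to a universal sign, $\alpha(\phi)$ is the class of the automorphism of the complex line bundle $\zeta$ given by $d\phi$ followed by parallel transport back along the tracks of the isotopy. Thus $\alpha(\phi^n)=n\alpha(\phi)$, and following $\phi_t$ by a contact isotopy does not change $\alpha$.

\begin{lemma}\label{deck}
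If $a\in H^1(M;\Z)$ satisfies $a\cup e(\zeta)=0$, then there is such a $\phi$ which fixes $D_*$ and has $\alpha(\phi)=\pm2a$.
\end{lemma}

\begin{proof}
Choose a standard overtwisted disk disjoint from $D_*\cup\beta$, and a ball $V$ containing all three. Trivialize $TM$, so that the unit normal of $\zeta$ is a map $u$ to the unit imaginary quaternions. Represent $a$ by a map $e^{i\theta}:M\to S^1$ equal to $1$ on $V$, and put $R=\cos\theta+u\sin\theta:M\to S^3$. The map $R$ factors through $(e^{i\theta},u):M\to S^1\times S^2$, whose degree is $\frac12\langle a\cup e(\zeta),[M]\rangle=0$. So there is a homotopy $R_t$ from $1$ to $R$ relative to $V$.

Conjugation by $R$ fixes $u$ and rotates $\zeta$ through the angle $2\theta$. Hence $R_tuR_t^{-1}$ defines a loop of plane fields whose clutching automorphism has class $2a$. By Theorem~\ref{Eli}, this loop is homotopic to a loop of contact structures stationary near $D_*\cup\beta$. Let $\phi_t$ be its Gray isotopy.
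\end{proof}

\section{Configurations of surfaces in 4-manifolds}

We recall Konno's invariant~\cite{Ko}, with a proof of the property we need. Let $X$ be closed and oriented, with $d(\s)=-k$ and $b^+(X)\geq k+2$. The {\em adjunction complex} $\mathcal A(X,\s)$ has as vertices the closed, connected, oriented, embedded surfaces $\Sigma$ of genus $g\geq1$ with
$$\Sigma\cdot\Sigma=0,\qquad|\langle c_1(\s),\Sigma\rangle|>2g-2.$$
Its simplices are the finite sets of pairwise disjoint surfaces.

\begin{prop}\label{Konno}
There is a homomorphism $\SW_\s:H_{k-1}(\mathcal A(X,\s))\to\F$ with the following property. Let $\Sigma_1,\dots,\Sigma_k$ be vertices and $f_1,\dots,f_k$ diffeomorphisms preserving $\s$, such that the sets $\Sigma_i\cup\mathrm{supp}(f_i)$ are pairwise disjoint. Then the value of $\SW_\s$ on
$$\{\Sigma_1,f_1\Sigma_1\}\ast\cdots\ast\{\Sigma_k,f_k\Sigma_k\}$$
is the families invariant of the mapping torus of $f_1,\dots,f_k$.
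\end{prop}

\begin{proof}
Let $\mathcal M$ be the contractible space of metrics on $X$. Let $\mathcal U\subset\mathcal M$ be the open set of metrics for which the unperturbed Seiberg--Witten equations have no solution. Counting solutions over a relative cycle, after a small generic perturbation, gives a homomorphism
$$H_{k-1}(\mathcal U)\cong H_k(\mathcal M,\mathcal U)\to\F.$$
The bound on $b^+$ excludes reducibles over cycles and over homologies between them. We will map each finite subcomplex $K\subset\mathcal A(X,\s)$ to $\mathcal U$.

Choose tubular neighborhoods of the vertices of $K$, disjoint for adjacent vertices. In each one choose a {\em neck} $\Sigma\times S^1\times[0,1]$, namely a collar of its boundary. Give the neck a product metric in which $\Sigma$ has area $1$ and constant curvature, and $S^1$ has length $1$. Choose functions $\mu_\Sigma\geq0$ on $|K|$ with no common zero, $\mu_\Sigma$ having compact support in the open star of $\Sigma$. By a partition of unity there are metrics $g_p$, $p\in|K|$, which restrict to the product metric on the neck of $\Sigma$ whenever $p\in\mathrm{supp}\,\mu_\Sigma$. Let $g_p^T$ be the result of lengthening each neck by $T\mu_\Sigma(p)$.

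We argue as in~\cite{KM1}. If there is a solution, the Weitzenb\"ock formula shows that its Chern form $\gamma$ satisfies $\|\gamma^+\|^2\leq\|\mathrm{scal}\|^2/32\pi^2$ in $L^2$. Hence
$$\|\gamma\|^2\leq\|\mathrm{scal}\|^2/16\pi^2-c_1(\s)^2.$$
A unit length of the neck of $\Sigma$ contributes at least $\langle c_1(\s),\Sigma\rangle^2$ to the left side and exactly $(2g-2)^2$ to the right side. The rest of the right side is bounded independently of $p$ and $T$. So $g_p^T\in\mathcal U$ for all $p$ once $T$ is large.

For large $T$, the homotopy class of $p\mapsto g_p^T$ is independent of the functions and metrics, by linear interpolation and the same estimate. To compare two systems of necks, choose a third which is much closer to the surfaces. Over each simplex its necks are disjoint from those of either system, so the construction applies over $|K|\times[0,1]$. This defines $\SW_\s$.

For the last assertion, identify the join radially with $\partial[-1,1]^k$. Use as the neck of $f_i\Sigma_i$ the image of the neck of $\Sigma_i$. Start with a metric $g$ which is the product metric on the necks of the $\Sigma_i$. Over $t\in[-1,1]^k$, modify it near $\Sigma_i\cup\mathrm{supp}(f_i)$ according to $t_i$ alone. For $|t_i|\leq\frac12$, interpolate between $g$ and $(f_i)_*g$. For $t_i\leq-\frac12$ stretch the neck of $\Sigma_i$, and for $t_i\geq\frac12$ stretch that of $f_i\Sigma_i$, reaching the extra length $T$ at $t_i=\pm1$. On the boundary of the cube this is a family of the above kind, and $f_i$ identifies the metrics on the faces $t_i=\pm1$. So the family descends to the mapping torus, and both invariants count the same solutions.
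\end{proof}

\section{Independence of triangle cycles}

\begin{prop}\label{indep}
Let $(Z,\omega)$ and $\zeta=\xi\ast\triangle^k$ be as in Theorem~\ref{general}. Let $\phi_1,\dots,\phi_r$ be contactomorphisms of $\zeta$, each with a smooth isotopy from the identity, such that the numbers
$$\kappa_n=\langle\alpha(\phi_n)\cup[\omega|_M],[M]\rangle$$
are distinct. Then $\phi_1z,\dots,\phi_rz$ are linearly independent in $H_{k-1}(\KK)$. In particular $z\neq0$.
\end{prop}

\begin{proof}
It suffices to derive a contradiction from $\sum_n\phi_nz=0$ with $r\geq1$. By Lemma~\ref{trivial}, we may perturb the $\phi_n$ so that the links $\phi_n(H\cup\bigcup_i\partial D_i^+\cup\bigcup_i\partial D_i^-)$ are pairwise disjoint. Let $K\subset\KK$ be a finite subcomplex which contains the spheres $\phi_n(O)$ and in which their sum bounds. Perturb the remaining vertices of $K$ so that the boundaries of all vertices and the links $\phi_n(H)$ are pairwise disjoint. Choose thin disjoint tubular neighborhoods of all these curves.

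\medskip
\noindent\textit{Step 1: the 4-manifold.} For each vertex $D$ of $K$, take a Legendrian approximation of $\partial D$ in its tubular neighborhood, so that $tb-rot=sl(\partial D)$. In a small Darboux ball, form its connected sum with $g_D\geq1$ right-handed trefoils with $(tb,rot)=(1,0)$. This adds $2g_D$ to $tb$ and preserves $rot$. Call the result $\Lambda_D$, and take $g_D$ so large that $tb(\Lambda_D)\geq4$.

Attach Weinstein handles to a piece $M\times[0,2]$ of the symplectization of $\zeta$, along all $\Lambda_D$ and all $\phi_n(H)$. Attach $2k+2$ further handles along knots with $tb\geq2$ in disjoint Darboux balls. The new boundary is obtained from $(M,\xi)$ by Legendrian surgery, as one sees by attaching the handles along $\phi_1(H)$ first. So it is weakly fillable and has a simply connected cap. Adding this cap gives a cap $U$ of $(M,\zeta)$. Define the closed smooth manifold
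$$X=Z\cup_MU.$$
The further handles ensure that $b^+(X)\geq2k+2$.

\medskip
\noindent\textit{Step 2: its decompositions.} Fix $n$, and regard the handles along $\phi_n(H)$ as attached first. The rest of $U$ is a cap $U_n$ of $(M,\xi)$, where the boundary is identified by $\phi_n$ outside the $\beta_i$. Turned upside down, $U_n$ is a simply connected manifold with 2-handles attached, so it is simply connected. By Lemma~\ref{glue}, $X_n=Z\cup U_n$ has a symplectic form $\omega_n$ extending $\omega$. The hypothesis on $H_1(Z;\R)$ gives $b_1(X_n)=0$.

The chosen isotopy of $\phi_n$ identifies $X$ with $Z\cup_{\phi_n}U$. The latter is obtained from $X_n$ by replacing $k$ four-balls by copies of $N^\circ$. Thus
$$X\cong X_n\#k(S^2\times S^2),\qquad b^+(X_n)\geq k+2.$$
As the $i$-th punctured summand $N_{n,i}^\circ\subset U$ we take $\phi_n(\beta_i)\times[0,1]$ together with the handles along $\phi_n(L_i\cup L_i')$, extended vertically down to level $1$.

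Let $\s_n$ be the connected sum of the canonical spin$^c$ structure of $X_n$ with the spin structures of the summands. Then $d(\s_n)=-k$. We claim that
\begin{equation}\label{chern}
c_1(\s_n)|_U=c_1(U),\qquad(c_1(\s_m)-c_1(\s_n))\cdot[\omega_n]=\epsilon(\kappa_m-\kappa_n)
\end{equation}
for a universal sign $\epsilon$. Here $[\omega_n]$ is extended by zero over the summands.

To see this, note that the anticanonical bundles of $Z$ and $U$ restrict on $M$ to $\xi$ and $\zeta$. Let $\vartheta:\xi\to\zeta$ be an isomorphism equal to the identity outside the $\beta_i$. Glue the two bundles over $Z\cup_{\phi_n}U$ by $d\phi_n\circ\vartheta$. Outside the summands the result is the anticanonical bundle of $X_n$, by Lemma~\ref{glue}. On the summands it is trivial. Indeed, a push-off of $L$ or $L'$ is transversely isotopic to $T^+$, so $tb-rot=1$ and the rotation numbers vanish. Hence the glued bundle has Chern class $c_1(\s_n)$. On $X$ it is the bundle glued by $\vartheta$ followed by an automorphism of $\zeta$ of class $\pm\alpha(\phi_n)$. Therefore $c_1(\s_m)-c_1(\s_n)$ is, up to a universal sign, the image of $\alpha(\phi_m)-\alpha(\phi_n)$ under the Mayer--Vietoris map $H^1(M)\to H^2(X)$. Since $[\omega_n]$ restricts to $[\omega|_M]$, we obtain \eqref{chern}.

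Choose $m$ so that $\epsilon\kappa_m$ is minimal, and put $\s=\s_m$. By \eqref{chern}, $c_1(\s)$ vanishes on every $N^\circ_{n,i}$. So for each $n$, $\s$ is the connected sum of the spin structures with a spin$^c$ structure $\mathfrak t_n$ on $X_n$, and $d(\mathfrak t_n)=0$. Theorem~\ref{Taubes} and \eqref{chern} give
\begin{equation}\label{delta}
\SW(X_m,\mathfrak t_m)=1,\qquad\SW(X_n,\mathfrak t_n)=0\quad\text{for }n\neq m.
\end{equation}

\medskip
\noindent\textit{Step 3: the surfaces.} For a vertex $D$ of $K$, let $\Sigma_D\subset U$ be the union, with corners rounded, of three pieces:
\begin{enumerate}
\item the disk $(D\times\{\frac12\})\cup(\partial D\times[\frac12,1])$;
\item a cobordism of genus $g_D$ from $\partial D$ to $\Lambda_D$, contained in the product of the tubular neighborhood of $\partial D$ with $[1,2]$;
\item the core of the handle attached along $\Lambda_D$.
\end{enumerate}
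Adjacent vertices give disjoint surfaces. We have $\Sigma_D\cdot\Sigma_D=tb(\Lambda_D)-1$ and $\langle c_1(\s),\Sigma_D\rangle=rot(\Lambda_D)$; see~\cite{Go}. Since $sl(\partial D)\geq1$, the surface $\Sigma=\Sigma_D$ satisfies
\begin{equation}\label{violate}
\Sigma\cdot\Sigma\geq3,\qquad\Sigma\cdot\Sigma-\langle c_1(\s),\Sigma\rangle\geq2g(\Sigma).
\end{equation}

Write $\Sigma_{n,i}^\pm$ for the surface of $\phi_n(D_i^\pm)$. It meets $N^\circ_{n,i}$ in the disk $P^\pm$. Let $f_{n,i}$ be the diffeomorphism of Lemma~\ref{reflect} on $N^\circ_{n,i}$, extended by the identity, and put $\Sigma'_{n,i}=f_{n,i}(\Sigma^+_{n,i})$. This surface also satisfies \eqref{violate}, and it meets $\Sigma^-_{n,i}$ in exactly three positive points. For fixed $n$, the $k$ sets $N^\circ_{n,i}\cup\Sigma^+_{n,i}\cup\Sigma^-_{n,i}$ are pairwise disjoint.

\medskip
\noindent\textit{Step 4: blowing up.} Choose a finite set $Q\subset X$ so that each of the surfaces $\Sigma=\Sigma_D$ or $\Sigma'_{n,i}$ contains exactly $\Sigma\cdot\Sigma$ points of $Q$. We include in $Q$ the three points of each $\Sigma'_{n,i}\cap\Sigma^-_{n,i}$. We require that these lie on no third surface, and that every other point of $Q$ lie on just one surface. We also require that the points on $\Sigma^+_{n,i}$ and $\Sigma'_{n,i}$ lie inside $N^\circ_{n,i}$. This is possible by general position, where the surfaces and summands with the same index $n$ are perturbed together.

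Blow up $Q$, using oriented charts in which the surfaces are complex lines. We get $(\tilde X,\tilde\s)$, with $c_1(\tilde\s)$ equal to $1$ on each exceptional sphere. A blow-up on $\Sigma$ lowers both $\Sigma\cdot\Sigma$ and $\langle c_1,\Sigma\rangle$ by one. By \eqref{violate}, all proper transforms $\tilde\Sigma$ are therefore vertices of $\mathcal A(\tilde X,\tilde\s)$. The map $D\mapsto\tilde\Sigma_D$ is simplicial on $K$. If $y_n$ denotes the image of $[\phi_n(O)]$, then
\begin{equation}\label{relation}
y_1+\dots+y_r=0.
\end{equation}

Fix $n$. The surface $\tilde\Sigma'_{n,i}$ is disjoint from $\tilde\Sigma^-_{n,i}$, and from all the surfaces with indices $(n,j)$, $j\neq i$. By contiguity, $y_n$ is also the class of
$$\{\tilde\Sigma^+_{n,1},\tilde\Sigma'_{n,1}\}\ast\cdots\ast\{\tilde\Sigma^+_{n,k},\tilde\Sigma'_{n,k}\}.$$
Inside $N^\circ_{n,i}$, the surfaces $\Sigma^+_{n,i}$ and $\Sigma'_{n,i}$ are disks with connected complements which contain the same number of points of $Q$. So we can isotope $f_{n,i}$, keeping its support in $N^\circ_{n,i}$ and keeping the relation $f_{n,i}(\Sigma^+_{n,i})=\Sigma'_{n,i}$, until it permutes the points of $Q\cap N^\circ_{n,i}$ and respects their charts. It then lifts to a diffeomorphism $\tilde f_{n,i}$ of $\tilde X$ taking $\tilde\Sigma^+_{n,i}$ to $\tilde\Sigma'_{n,i}$. This lift permutes the oriented exceptional spheres and acts by $-1$ on the homology of the $i$-th $S^2\times S^2$. In particular it preserves $\tilde\s$.

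Now $\tilde X=\tilde X_n\#N$, where $\tilde X_n$ is a blow-up of $X_n$ and $N$ is the sum of the $k$ blown-up summands. We have $b^+(N)=k$ and $c_1(\tilde\s|_N)^2=\mathrm{sign}(N)$. For the mapping torus of $\tilde f_{n,1},\dots,\tilde f_{n,k}$, the bundle $H^+(N)$ is the sum of the M\"obius bundles pulled back from the $k$ factors of $T^k$. Its top Stiefel--Whitney class is nonzero. Proposition~\ref{Konno}, Theorem~\ref{BK} and the blow-up formula give
$$\SW_{\tilde\s}(y_n)=\SW(X_n,\mathfrak t_n).$$
By \eqref{delta} these numbers add up to $1$, which contradicts \eqref{relation}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $c$ be as in Proposition~\ref{realize}. Then $o(\partial c)=z\neq0$ by Proposition~\ref{indep}, so $\partial c$ is exotic.

Suppose $[\omega|_M]\notin\R\,e(\xi)$. Since $e(\zeta)=e(\xi)$ is an integral class, there is $a\in H^1(M;\Z)$ with $a\cup e(\zeta)=0$ and $a\cup[\omega|_M]\neq0$. Let $\phi$ be given by Lemma~\ref{deck}. The elements $c_n=(\phi^n)_*c$, $n\in\Z$, lie in $E_k(M,\zeta)$. By \eqref{equiv} we have $o(\partial c_n)=\phi^nz$, and these classes are linearly independent by Proposition~\ref{indep}. For $k\geq2$ the map $o$ is a homomorphism, so $\partial E_k(M,\zeta)$ surjects onto an infinite $\F$-vector space and is not finitely generated.

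From now on let $k=1$. Consider overtwisted disks $\Delta,\Delta'$ which are disjoint from violating disks $D,D'$ respectively. If a contact isotopy takes $\Delta$ to $\Delta'$, it takes a violating disk very near $\Delta$ to one very near $\Delta'$. By Lemma~\ref{trivial}, $D$ and $D'$ then lie in the same component of $\KK$. Since $z=[D_1^+]+[D_1^-]\neq0$, the disks $\Delta_1^+$ and $\Delta_1^-$ are not contact isotopic. In case (2) the disks $\phi^n(D_1^\pm)$ occupy infinitely many components, so the $\phi^n(\Delta_1^\pm)$ represent infinitely many isotopy classes.

It remains to show that $E_1(M,\zeta)$ is not finitely generated in case (2). Let $\CC_\beta$ and $\PP_\beta$ be the spaces of contact structures and plane fields equal to $\zeta$ near $\beta$, and put $G=\ker(\pi_1\CC_\beta\to\pi_1\PP_\beta)$. Evaluation at the center of $\beta$ fibers $\CC(M)$ and $\PP(M)$ over $S^2$. The fibers are weakly equivalent to $\CC_\beta$ and $\PP_\beta$, in the first case by the parametric Darboux theorem. Comparing the two exact sequences shows that $G\to E_1(M,\zeta)$ is onto. Its kernel lies in the image of $\pi_2(S^2)$ and is therefore cyclic. So it suffices to show that $G$ is not finitely generated.

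Attach another bypass triangle inside $\beta$. This gives $\zeta'=\xi\ast\triangle^2$, with new disks $D_2^\pm$. A loop $\ell\in G$ has a Gray monodromy $g$ supported in $M\setminus\beta$, which is also a contactomorphism of $\zeta'$. As such it is contact isotopic to the identity. Indeed, with the triangle attached, $\ell$ is a loop of contact structures which is stationary near an overtwisted disk and contractible through plane fields relative to that disk. It is therefore contractible by Theorem~\ref{Eli}. Define
$$\Theta(\ell)=\big[(gD_*+D_*)\ast(D_2^++D_2^-)\big]\in H_1(\KK(M,\zeta')).$$
This class depends only on the components of $gD_*$ and $D_*$ in the complex of violating disks of $M\setminus\beta$. So it is well defined, by the proof of Lemma~\ref{trivial} applied in $M\setminus\beta$. If $\ell'$ has monodromy $g'$, then the loop with monodromy $gg'$ is sent to $\Theta(\ell)+g\,\Theta(\ell')$. This equals $\Theta(\ell)+\Theta(\ell')$ by Lemma~\ref{trivial} for $\zeta'$. Hence $\Theta$ is a homomorphism.

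The constructions of Section~5 were stationary near $\beta$. So the $c_n$ lie in $G$, and $\phi$ is a contactomorphism of $\zeta'$ with the same class $\alpha(\phi)$. The proof of Proposition~\ref{realize} shows that $D_*$ is disjoint from $D_1^+$, and that its image under the monodromy of $c$ is disjoint from $D_1^-$. Thus $\Theta(c_n)=\phi^nz'$, where $z'$ is the triangle cycle of $\zeta'$. These classes are linearly independent by Proposition~\ref{indep} with $k=2$. So $G$ surjects onto an infinite $\F$-vector space.
\end{proof}

Now let $M$ be irreducible, and let $x$ be its Thurston norm. For each nonzero $y\in H_2(M;\Z)$, Gabai~\cite{Ga} constructed a taut foliation whose Euler class takes the value $-x(y)$ on $y$. By~\cite{ET}, and~\cite{Bo,KR} when the foliation is not smooth, it is approximated by a contact structure $\xi_y$ for which $(M,\xi_y)$ is one of the two weakly convex boundary components of a symplectic $M\times[-1,1]$. Both components are weakly fillable~\cite{El3}. Closing the other one by Lemma~\ref{glue} gives a simply connected weak filling $(Z,\omega)$ of $\xi_y$.

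\begin{proof}[Proof of Theorem~\ref{main}]
Take $\xi=\xi_y$ for any $y\neq0$. Since $H_1(Z)=0$, the map $H^2(Z;\R)\to H^2(M;\R)$ is onto. Being a weak filling is an open condition and $b_1(M)\geq2$, so we can perturb $\omega$ until $[\omega|_M]\notin\R\,e(\xi)$. Put $\zeta_k=\xi\ast\triangle^k$ and apply Theorem~\ref{general}(2).

For $k\geq2$ both groups in the statement are abelian and have subgroups which are not finitely generated. This proves (2). For $k=1$, the kernel of $\partial$ on $E_1(M,\zeta_1)$ lies in the image of $\pi_1\Diff_0(M)$. That group is finitely generated and abelian because $M$ is Haken~\cite{Ha1,Ha2}. Hence $\partial E_1(M,\zeta_1)$ is not finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{norm}]
We first show that $E_k(M,\zeta)=0$ if $e(\zeta)$ lies outside the dual unit ball. This half is in the spirit of~\cite{Fe}. There is a closed connected surface $S$ with $|\langle e(\zeta),S\rangle|>\max(0,-\chi(S))$. By Eliashberg's inequality~\cite{El2}, every contact structure homotopic to $\zeta$ is overtwisted in every neighborhood of every parallel copy of $S$. Fix disjoint open neighborhoods $W_0,\dots,W_{k+1}$ of $k+2$ such copies.

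Let $(\zeta_b)_{b\in S^k}$ represent an element of $E_k(M,\zeta)$. For each $b_0$ and $j$, choose a standard overtwisted disk of $\zeta_{b_0}$ in $W_j$. For $b$ near $b_0$, a Gray isotopy cut off inside $W_j$ makes $\zeta_b$ agree with $\zeta_{b_0}$ near this disk. Take the barycentric subdivision of a fine triangulation of $S^k$, and give the barycenter of a $j$-simplex the color $j$. Open stars of vertices of the same color are disjoint. For a vertex $v$ of color $j$, cut off the isotopy in $W_j$ within the open star of $v$. After this homotopy, $\zeta_b$ is constant near an overtwisted disk $\Delta_v\subset W_j$ for $b$ in the dual cell $B_v$.

Let $\eta_{b,t}$ be a homotopy of plane fields from $\zeta_b$ to $\zeta$. Choose a standard overtwisted disk $\Delta\subset W_{k+1}$ of $\zeta$, and a function $\rho:M\to[0,1]$ supported in $W_{k+1}$ and equal to $1$ near $\Delta$. At a point $p\in M$, replace the time $t$ by $s\rho(p)$ for $s\in[0,1]$, and by $\rho(p)+(s-1)(1-\rho(p))$ for $s\in[1,2]$. This gives a family of plane fields over the disk $(S^k\times[0,2])/(S^k\times\{2\})$. It is constant near $\Delta_v$ over $B_v\times[0,1]$, and constant near $\Delta$ for $s\geq1$. Lemma~\ref{moving} turns it into a null-homotopy of $(\zeta_b)$ through contact structures.

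Thus the Euler classes in the statement form a finite subset of the dual unit ball. By Theorem~\ref{general}(1), this subset contains $e(\xi_y\ast\triangle^k)=e(\xi_y)$ for every nonzero integral class $y$. Its convex hull therefore has the same support function as the ball on all integral classes. By homogeneity and continuity the two support functions agree, so the two convex sets are equal.
\end{proof}

\end{document}
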